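\documentclass[12pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\lk}[1]{\mathsf{#1}}

\begin{document}
\title{Information-Theoretic Caching:\\ The Limits of Single-Letter Characterization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the caching model of Wang, Lim, and Gastpar, two users are served by up to six links. Single-letter rate regions are known for three choices of links, and the general case was left open. In this paper, it is shown that the known list is complete. For every choice of links that it does not cover, the optimal rate region is uncomputable, even when the data and the requests are independent and uniformly distributed. Thus, no single-letter or finite-letter characterization with computable cardinality bounds exists. This applies in particular to two private caches with one common update, and the proof extends to distributed function computation with two encoders. Finally, two conjectures on the relation between this model and the static request model are disproved.
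\end{abstract}

\section{Introduction}
Consider two viewers attached to the same base station. Overnight, a provider fills the memories of their devices without knowing what they will ask for. During the day, the requests arrive one at a time, and the provider broadcasts whatever is still missing. How much memory is needed for a given amount of daytime traffic?

Wang, Lim, and Gastpar \cite{WLG} posed this question as a source coding problem, motivated by the coded caching of Maddah-Ali and Niesen \cite{MN}. A cache encoder sees the data, an update encoder sees the data and the requests, and each user wants a function of both. For one user they found a single-letter formula for the optimal rate region. They extended it to three two-user networks, each obtained by deleting some links from the general one. These networks do not include the situation above, with two private caches and a common update.

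One would like a formula for the general two-user network. We prove that there is none. More precisely, the theorems of \cite{WLG} cannot be extended to any further choice of links.

\subsection{Related Works}
Inner and outer bounds for several users with private caches and a common update were given in \cite{LWG}. The broader question of which memoryless networks admit single-letter solutions goes back at least to K\"orner \cite{Korner}. Particular formulas are known to fail, a recent example being Marton's inner bound \cite{HLL}, but such results leave room for other formulas.

Undecidability is known for the solvability of network coding \cite{Li} and for membership in the closure of the entropic cone \cite{Yashfe}. In these problems the number of nodes or variables is unbounded, and undecidability of exact membership does not by itself exclude approximation. Capacity is uncomputable for channels with memory \cite{EP}. Here the source is memoryless, the network is fixed and has three links, and approximation is excluded.

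Our proof rests on two deep results. The first is the undecidability of subgroup tests, due to Bowen, Chapman, Lubotzky, and Vidick \cite{BCLV,BCV}, which builds on $\mathsf{MIP}^*=\mathsf{RE}$ \cite{JNVWY}. The second is the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners, and Tao \cite{GGMT}. The coding scheme is a nonabelian form of the coset scheme of K\"orner and Marton \cite{KM}. Conditionally independent resampling is used as in Tao's entropic Balog--Szemer\'edi--Gowers lemma \cite{Tao}, and permutations are extracted by linearity testing \cite{BLR,BCHKS}. The idea of encoding group relations in a network appears in \cite{Dougherty,Li}.

\subsection{Summary of Results}
\begin{itemize}
\item Theorem \ref{thm:main} classifies all $64$ choices of links. The $48$ covered by \cite{WLG} have single-letter characterizations, and the other $16$ have uncomputable rate regions.
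\item Theorem \ref{thm:halt} gives the underlying reduction from the halting problem.
\item Corollary \ref{cor:KM} gives the same negative answer for distributed function computation.
\item Example \ref{ex:static} disproves both conjectures at the end of \cite[Section V]{WLG}.
\end{itemize}
Section \ref{sec:problem} states the problem, Section \ref{sec:two} treats the two-user case, Section \ref{sec:static} treats the static request model, and Section \ref{sec:conc} concludes. The longer proofs are in the appendices.

\subsection{Notations}
We write $[k]=\{1,\ldots,k\}$ and use $\triangle$ for symmetric difference. Logarithms are to base two. Operations on letters are applied to sequences letter by letter. Dimensions are over the prime field $\FF_p$.

\section{Problem Statement}\label{sec:problem}
An \emph{instance} consists of a discrete memoryless source $\langle X,Y\rangle$ with finite alphabets and a rational pmf, and two functions $f_1(x,y)$ and $f_2(x,y)$. The cache encoder maps $X^k$ to three messages, sent on links $\lk{c1},\lk{c2},\lk{c12}$. The update encoder maps $(X^k,Y^k)$ to three messages, sent on links $\lk{u1},\lk{u2},\lk{u12}$. The digits name the users who receive the link. User $\ell$ also knows $Y^k$ and must recover $(f_\ell(X_i,Y_i))_{i\in[k]}$. The optimal rate region $\mathcal R^\star_{\sf full}$ is the closure of the set of rate tuples for which the block error probability can be made to vanish.

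A \emph{configuration} $\mathcal C$ is a set of links. Its region $\mathcal R^\star_{\mathcal C}$ consists of the tuples in $\mathcal R^\star_{\sf full}$ that are zero outside $\mathcal C$. We say that $\mathcal C$ has an \emph{effective converse} if some algorithm, given an instance and a rational tuple that is zero outside $\mathcal C$, halts exactly when the tuple is not in $\mathcal R^\star_{\mathcal C}$.

\begin{remark}\label{rem:sl}
By a single-letter characterization we mean, as in \cite{WLG}, finitely many linear inequalities among rates and entropies, required to hold for some auxiliary random variables with a prescribed factorization and computable cardinality bounds. A tuple lies outside such a region exactly when a computable continuous function is negative on a product of simplices. A grid search confirms this whenever it is true, so an effective converse results. The same holds for an $F$-letter characterization with computable $F$, for a computable sequence of outer bounds converging to the region, and for an algorithm that approximates the region to any accuracy.
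\hfill$\lozenge$\end{remark}

\section{The Two-User Case}\label{sec:two}
\begin{theorem}\label{thm:main}
For a configuration $\mathcal C$, the following are equivalent.
\begin{enumerate}
\item $\mathcal C$ is contained in one of
\[
\{\lk{c1},\lk{c2},\lk{c12},\lk{u1},\lk{u2}\},\quad
\{\lk{c12},\lk{u1},\lk{u2},\lk{u12}\},\quad
\{\lk{c2},\lk{c12},\lk{u2},\lk{u12}\},\quad
\{\lk{c1},\lk{c12},\lk{u1},\lk{u12}\}.
\]
\item $\mathcal R^\star_{\mathcal C}$ has a single-letter characterization valid for all instances.
\item $\mathcal C$ has an effective converse.
\item $\mathcal C$ contains none of $\{\lk{c1},\lk{c2},\lk{u12}\}$, $\{\lk{u1},\lk{c2},\lk{u12}\}$, $\{\lk{c1},\lk{u2},\lk{u12}\}$.
\end{enumerate}
If Statement 4 fails, there is no effective converse even for instances with $X$ and $Y$ independent and uniform.
\end{theorem}

The sets in Statement 1 are those of \cite[Theorems 2--4]{WLG}, with the last one obtained by exchanging the users. The new implication, from 3 to 4, follows from the next theorem.

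\begin{theorem}\label{thm:halt}
From a Turing machine one can compute a sequence of instances, each with $X$ and $Y$ independent and uniform and each with a triple of computable rates $(R_0,R_1,R_2)$, such that the following hold.
\begin{enumerate}
\item If the machine halts, every triple is achievable with zero error on the links $(\lk{u12},\lk{c1},\lk{c2})$.
\item If the machine does not halt, some triple, placed on $(\lk{u12},\lk{u1},\lk{c2})$, is not in $\mathcal R^\star_{\sf full}$.
\end{enumerate}
\end{theorem}

Since $\lk{u1}$ can carry anything that $\lk{c1}$ can, both statements hold for both choices of the second link. We prove the theorem through three reductions.

\subsection{Caching over a Group}
Let $G$ be a finite group. Suppose that its underlying set carries a second, abelian, group law $\boxplus$, and that $z:(G,\boxplus)\to(\mathcal Z,+)$ is a surjective homomorphism. Put $g=\log|G|$ and $h=\log|\mathcal Z|$.

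A subgroup $\Psi\le G^k$ is \emph{transversal} if $|\Psi|=|\mathcal Z|^k$ and $z$ is injective on $a\Psi b$ for all $a,b\in G^k$. An \emph{$\epsilon$-pair} consists of independent random elements $A,A'$ of $G^k$, for some $k$, such that
\[
H(z(A))\ge k(h-\epsilon),\qquad H(z(A'))\ge k(h-\epsilon),\qquad H(AA'^{-1})\le k(h+\epsilon).
\]

For a positive integer $N$, define an instance by
\[
X=(A,K^{(0)},K^{(1)},T^{(1)},\ldots,T^{(N)}),\qquad Y=(J,L,C).
\]
All components are independent and uniform, with $A,C,T^{(j)}\in G$, $K^{(0)},K^{(1)}\in\mathcal Z$, $J\in\{0,1\}$, and $L\in[N]$. Let
\begin{gather*}
B=T^{(L)}\boxplus C,\qquad P=AB,\qquad Q=z(P)+K^{(J)},\\
f_1=\big(B,Q,z(T^{(1)}),\ldots,z(T^{(N)})\big),\qquad f_2=(P,K^{(0)},K^{(1)}),\\
(R_0,R_1,R_2)=(g,\,Nh,\,g+h).
\end{gather*}
The table $T$ hides $B$ from the cache encoder. The demand of User 1 will force the common update essentially to ignore $A$.

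\begin{proposition}\label{prop:cache}
1) If some $G^k$ has a transversal subgroup, this triple is achievable with zero error on $(\lk{u12},\lk{c1},\lk{c2})$. 2) If the triple on $(\lk{u12},\lk{u1},\lk{c2})$ is in $\mathcal R^\star_{\sf full}$, then $G$ has a $(c/N)$-pair, where $c$ depends only on $|G|$.
\end{proposition}
\begin{IEEEproof}
Part 2 is proved in Appendix \ref{app:cache}. For Part 1, work in blocks of length $k$. User 1 caches every $z(T^{(j)})$. User 2 caches $K^{(0)},K^{(1)}$, and the coset $A\Psi$. The update consists of $Q$ and the coset $\Psi B$. Each coset costs $g-h$ bits per letter, so the rates are as stated. User 1 knows $z(B)=z(T^{(L)})+z(C)$, which identifies $B$ within $\Psi B$. User 2 knows $z(P)=Q-K^{(J)}$, which identifies $P$ within $(A\Psi)(\Psi B)=A\Psi B$.
\end{IEEEproof}

\subsection{Groups from Wirings}
Fix $m$ \emph{left slots} and $m$ \emph{right slots}. For a positive integer $k$, a \emph{node} is a pair $(i,\kappa)$ with $i\in[k]$ and $\kappa$ a slot. The sets $\mathcal N^-$ and $\mathcal N^+$ of left and right nodes each have $n=km$ elements. A \emph{wiring of size $k$} is a perfect matching between them.

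A \emph{test} is a partition of the slots into classes, some of which are \emph{marked}. Its \emph{cells} are the sets $\{i\}\times v$, where $i\in[k]$ and $v$ is a class; a cell is marked if its class is. A wiring \emph{passes with error $e$} if, for every family of marked cells, there is a union of cells that contains exactly those marked cells and splits at most $e$ matched pairs.

In the two \emph{basic tests} all classes are singletons, and either exactly the left slots or exactly the right slots are marked. Every wiring passes these with error zero. A \emph{wiring problem} is a finite list of tests that includes both basic tests. A wiring has \emph{error $e$} if it passes every test of the problem with error $e$.

Given a wiring problem, assign distinct odd primes $r_\tau$ to its tests $\tau$. Call a prime $p$ \emph{admissible} if $p\equiv-1$ modulo every $r_\tau$. There are infinitely many by Dirichlet's theorem. For such $p$, choose a nonsquare $\xi\in\FF_{p^2}$ and elements $\theta_\tau\in\FF_{p^2}^\times$ of order $r_\tau$. Each $\theta_\tau$ is a square and lies outside $\FF_p$.

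Let $V$ be the space of functions from slots to $\FF_{p^2}$. Let $V_0$ be the subspace of those with values in $\FF_p$ on left slots and in $\xi\FF_p$ on right slots. Let $\Gamma$ be a direct product of cyclic groups, with one factor of order $r_\tau$ for each test $\tau$ and each class $v$ of $\tau$. The generator of this factor acts on $V$ by multiplying the coordinates in $v$ by $\theta_\tau$. Write $\gamma\mapsto\gamma^*$ for the projection onto the product $\Gamma^*$ of the marked factors. Define
\[
G_p=V\rtimes\Gamma,\qquad (v,\gamma)(v',\gamma')=(v+\gamma v',\gamma\gamma'),\qquad z(v,\gamma)=(v+V_0,\gamma^*),
\]
and let $\boxplus$ be the direct product law on $V\times\Gamma$. Then $h=2m\log p+\log|\Gamma^*|$, and $|\Gamma|$ does not depend on $p$.

\begin{proposition}\label{prop:group}
1) If there is a wiring of size $k$ with error zero, then $G_p^k$ has a transversal subgroup for every admissible $p$. 2) If $G_p$ has an $\epsilon$-pair for every admissible $p$ and every $\epsilon>0$, then there are wirings whose ratio of error to size is arbitrarily small.
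\end{proposition}
\begin{IEEEproof}
Part 2 is proved in Appendix \ref{app:group}. For Part 1, regard $V^k$ as the space of functions on nodes, and let $V_1$ consist of those that agree on matched nodes. An element of $\Gamma^k$ has one coordinate for each cell of each test. For each marked cell of a test, choose a union of cells that contains it, contains no other marked cell, and splits no pair. Take the element of $\Gamma^k$ that equals the generator on these cells and is trivial elsewhere. These elements generate a group $\Delta$ that preserves $V_1$ and projects bijectively onto $(\Gamma^*)^k$. Thus $\Psi=V_1\rtimes\Delta$ has $p^{2n}|\Gamma^*|^k=|\mathcal Z|^k$ elements.

Suppose that two elements of $(v,x)\Psi(v',w)$ have the same image under $z$. Their $\Gamma^k$-parts lie in $x\Delta w$ and have the same marked coordinates, so they are equal. Their $V^k$-parts then differ by an element of $xV_1\cap V_0^k$. On a matched pair, this element has the form $(\theta t,\theta' t)\in\FF_p\times\xi\FF_p$, with $\theta,\theta'$ nonzero squares. Every element of $\FF_p$ is a square in $\FF_{p^2}$, so $t\ne0$ would make $\xi$ a square. Hence the difference is zero.
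\end{IEEEproof}

\subsection{The Halting Problem}
\begin{proposition}\label{prop:wire}
From a Turing machine one can compute a wiring problem with the following properties. If the machine halts, some wiring has error zero. Otherwise, the ratio of error to size is bounded away from zero over all wirings.
\end{proposition}
The proof is in Appendix \ref{app:wire}.

\begin{IEEEproof}[Proof of Theorem \ref{thm:halt}]
Compute the wiring problem of Proposition \ref{prop:wire}, and list the instances of Proposition \ref{prop:cache} for all admissible $G_p$ and all $N$. If the machine halts, apply Part 1 of Propositions \ref{prop:group} and \ref{prop:cache}. Conversely, suppose that every triple is in the region. Letting $N\to\infty$ gives $\epsilon$-pairs for every $p$ and $\epsilon$. Propositions \ref{prop:group} and \ref{prop:wire} then show that the machine halts.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{thm:main}]
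Statement 1 implies 2 by \cite[Theorems 2--4]{WLG}, and 2 implies 3 by Remark \ref{rem:sl}.

Assume Statement 4. If $\mathcal C$ lacks $\lk{u12}$, or has no private cache, it lies in the first or second set of Statement 1. If it contains $\lk{u12}$ and $\lk{c2}$, it contains neither $\lk{c1}$ nor $\lk{u1}$, so it lies in the third. The remaining case is symmetric.

Finally, suppose that Statement 3 holds and 4 fails. By symmetry, $\mathcal C$ contains $\lk{u12}$, $\lk{c2}$, and one of $\lk{c1},\lk{u1}$. Given a machine, run the effective converse in parallel on all instances of Theorem \ref{thm:halt} and all rational triples that strictly exceed $(R_0,R_1,R_2)$ in each coordinate. The regions are closed and are preserved by increasing rates. Hence some run stops exactly when the machine does not halt. This would make the halting problem decidable.
\end{IEEEproof}

Giving the other users constant demands extends the negative result to the network of \cite{LWG} with any fixed number of users greater than one. The proof also applies to the general K\"orner--Marton problem. There, two encoders separately observe the two components of a memoryless source, and a decoder must recover a given function of both.

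\begin{corollary}\label{cor:KM}
Distributed function computation with two encoders has no effective converse.
\end{corollary}
\begin{IEEEproof}
Let the encoders observe $\sa=(A,K^{(0)},K^{(1)})$ and $(B,Q,J)$, at rates $g+h$ and $g+1$, and let the decoder want $(f_2,J)$. A transversal subgroup achieves these rates as before.

Conversely, consider codes approaching these rates, with messages $M$ and $U$. Per letter, $H(\sa|B,Q,J)=g+h$, and $\sa$ can be recovered from $(M,B,Q,J)$. Therefore $I(M;B^k,Q^k,J^k)=o(k)$. Since $J^k$ is decoded, it follows that $H(J^k|U)=o(k)$, and so $H(U|J^k)\le kg+o(k)$. Thus \eqref{eq:hyp} of Appendix \ref{app:cache} holds for every $N$, and $\epsilon$-pairs exist for every $\epsilon$. The rest of the argument is unchanged.
\end{IEEEproof}

\section{The Static Request Model}\label{sec:static}
In the static request model, one request governs a block of data symbols and the update rate is averaged over the request. Coding is done \emph{within} a block. The model of Section \ref{sec:problem} corresponds to coding \emph{across} blocks, with one symbol taken from each. It is conjectured in \cite[Section V]{WLG} that coding across blocks is always at least as good, and that coding within blocks adds nothing once coding across blocks is allowed. Both conjectures fail on the two links used in \cite[Example 2]{WLG}.

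\begin{example}\label{ex:static}
Let $X$ and $Y$ be independent and uniform on $\FF_2^2$, and use only $\lk{c2}$ and $\lk{u12}$. Let $f_1=\langle Y,X\rangle$. Let $f_2=X$ if $Y\ne0$, and $f_2=0$ otherwise. We fix the update rate at $H(f_1|Y)=3/4$.

Within a block, view the first bits of two consecutive symbols as $\alpha\in\FF_4$ and their second bits as $\beta\in\FF_4$. Cache $\alpha+\omega\beta$, where $\omega\notin\FF_2$. If $y\ne0$, send $y_1\alpha+y_2\beta$, and otherwise send nothing. The two linear forms are independent for $y\ne 0$, so both users decode. The cache rate is $1$.

Across blocks, \cite[Theorem 4]{WLG} at this update rate requires a pmf $p_{V|X}$ with $H(f_2|V,f_1,Y)=0$, and a cache rate of at least $I(X;V|f_1,Y)$. Any two points of $\FF_2^2$ agree under some nonzero linear form, so $V$ must determine $X$. The cache rate is therefore at least $H(X|f_1,Y)=5/4$.
\hfill$\lozenge$\end{example}

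\section{Conclusion}\label{sec:conc}
We have determined which two-user caching configurations admit a single-letter characterization: they are exactly those already solved in \cite{WLG}. The hard instances have alphabets that grow with the Turing machine. The result does not exclude formulas without computable cardinality bounds, or solutions for special sources such as independent files. We do not know whether a single fixed instance can have an uncomputable region.

\appendices
\section{Proof of Proposition \ref{prop:cache} (Converse)}\label{app:cache}
All variables are now sequences of length $k$, and $k\to\infty$ with $G$ and $N$ fixed. The symbol $\delta$ stands for any bound $O(k/N)+o(k)$ whose first constant depends only on $|G|$. Put
\[
K=(K^{(0)},K^{(1)}),\qquad \sa=(A,K),\qquad \sbb=(B,Q,Y),
\]
and let $T$ be the whole table. Because of $C$, the variable $B$ is uniform and independent of $(\sa,T,J,L)$.

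A link of rate zero may carry $o(k)$ bits. Accordingly, let $M$ collect the cache messages of User 2, let $U$ collect its update messages, and let $U_1$ collect the remaining messages of User 1 together with the common cache. Then $M$ is a function of $(\sa,T)$ and $U$ is a function of $(\sa,T,Y)$. Moreover,
\begin{equation}\label{eq:hyp}
\begin{aligned}
H(M)&\le k(g+h)+o(k),&\quad H(U|Y)&\le kg+o(k),\\
H(P,K|M,U,Y)&=o(k),& H(U|\sbb,T)&=o(k).
\end{aligned}
\end{equation}
The third relation is Fano's inequality. For the fourth, the per-letter entropy $H(f_1|Y)=g+Nh$ equals the total rate of $(U,U_1)$. Fano's inequality for User 1 thus gives $H(U,U_1|f_1,Y)=o(k)$, and $f_1$ is a function of $(\sbb,T)$. We will use nothing about the code beyond \eqref{eq:hyp}.

We need a stable form of Shearer's inequality.
\begin{lemma}\label{lem:table}
If $I(L;\Theta|T)=o(k)$, then $H(L,T^{(L)}|\Theta)\ge k(\log N+g)-H(\Theta)/N-o(k)$.
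\end{lemma}
\begin{IEEEproof}
Let $V_i=(\Theta,T^{i-1},L^{i-1})$, where these superscripts refer to time. By the chain rule,
\begin{gather*}
H(L,T^{(L)}|\Theta)\ge\sum_i H(L_i,T_i^{(L_i)}|V_i),\\
\sum_i I(T_i;V_i)\le H(\Theta),\qquad \sum_i I(L_i;T_i,V_i)\le I(L;\Theta|T).
\end{gather*}
Choose $i$ uniformly and include it in $V_i$. By Pinsker's inequality, the law of $(L_i,T_i,V_i)$ is within total variation $o(1)$ of the law in which $L_i$ is uniform and independent of $(T_i,V_i)$. Under the latter law,
\[
H(L_i,T_i^{(L_i)}|V_i)=\log N+\frac1N\sum_{j}H(T_i^{(j)}|V_i)\ge\log N+g-\frac{I(T_i;V_i)}N .
\]
Conditional entropy is continuous in total variation, uniformly in the conditioning alphabet, and the lemma follows.
\end{IEEEproof}

\emph{Step 1: Both messages are tight.}
We have $H(\sa|\sbb,T)=k(g+h)$. Also $H(\sa|M,U,\sbb)=o(k)$, since $A=PB^{-1}$. Hence
\begin{equation}\label{eq:tight}
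k(g+h)-o(k)\le H(\sa|U,\sbb,T)\le H(M|U,\sbb,T)+o(k).
\end{equation}
Comparing with the bound on $H(M)$ gives
\begin{equation}\label{eq:M}
I(M;U,\sbb,T)=o(k),\qquad H(A|M,T)\le H(\sa)-H(M|T)\le kh+o(k).
\end{equation}

Lemma \ref{lem:table} with $\Theta=(M,\sa,J,C)$ yields $H(P|M,\sa,Y)\ge kg-\delta$. Since $P$ is decoded, both $I(U;P|M,\sa,Y)$ and $I(U;P|M,Y)$ are at least $kg-\delta$. As $H(U|Y)\le kg+o(k)$,
\begin{equation}\label{eq:U}
H(U|M,P,Y)\le\delta,\qquad I(U;\sa|M,Y)\le\delta.
\end{equation}
In particular, $H(K|M)=H(K|M,Y)\le I(U;K|M,Y)+o(k)\le\delta$. The variable $Q$ is uniform and independent of $(T,B,J)$, so \eqref{eq:M} gives
\begin{equation}\label{eq:z}
H(z(AB)|M,T,B)\ge H(Q|M,T,B,J)-H(K|M)\ge kh-\delta.
\end{equation}

\emph{Step 2: Resampling.}
Draw $\sa'=(A',K')$ from the law of $\sa$ given $(U,\sbb,T)$, conditionally independently of $\sa$. Then $(\sa',T,Y)$ has the law of $(\sa,T,Y)$ and produces the same $Q$ and $U$. Let $M'$ be its cache message, $P'=A'B$, and $\rho=A'A^{-1}=P'P^{-1}$. By \eqref{eq:U} and decodability,
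\[
H(P'|M,M',P,Y)\le H(U|M,P,Y)+H(P'|M',U,Y)\le\delta .
\]

We next remove $(L,C)$ from the conditioning. Let $\Theta=(M,M',P,P',B,J)$. Its entropy is $O(k)$, with a constant independent of $N$. By \eqref{eq:tight},
\[
I(L;\Theta|T)\le I(L;\sa'|\sa,B,J,T)\le H(\sa'|Q,B,J,T)-H(\sa'|U,\sbb,T)=o(k).
\]
Given $B$, the pairs $(L,C)$ and $(L,T^{(L)})$ determine each other. Lemma \ref{lem:table} therefore gives $I(L,C;\Theta)\le\delta$, and so $H(P'|M,M',P,J)\le\delta$. Since $P$ is independent of $(\sa,T,J)$, we obtain from \eqref{eq:M} that
\begin{equation}\label{eq:step}
I(\rho,M';\sa|T,J,M)\le I(P,M';\sa|T,J,M)+\delta\le I(M';U,\sbb,T)+\delta\le\delta.
\end{equation}

\emph{Step 3: A chain of four resamplings.}
Start with independent uniform $T,J,\sa_0$. For $s=1,\ldots,4$, draw a fresh $(L_s,C_s)$ and set $Y_s=(J_s,L_s,C_s)$, where $J_s=J$ for odd $s$ and $J_s=1-J$ for even $s$. Compute $\sbb_s$ and $U_s$ from $(\sa_{s-1},T,Y_s)$, and draw $\sa_s$ as in Step 2. By induction, each $(\sa_s,T,J)$ is uniform, so each step is a copy of Step 2. Given $(T,J)$, the variables $\sa_0,\ldots,\sa_4$ form a Markov chain.

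Let $M_s$ be the cache message of $(\sa_s,T)$ and let $\rho_s=A_sA_{s-1}^{-1}$. The chain rule, the Markov property, and \eqref{eq:step} give
\[
I\big((\rho_s,M_s)_{s=1}^4;\sa_0\,\big|\,T,J,M_0\big)\le\sum_{s=1}^4I(\rho_s,M_s;\sa_{s-1}|T,J,M_{s-1})\le\delta.
\]
As $A_4A_0^{-1}=\rho_4\rho_3\rho_2\rho_1$, adding $\sa_0$ to the conditioning below costs at most $\delta$. Hence, by \eqref{eq:M},
\begin{equation}\label{eq:small}
H(A_4A_0^{-1}|T,J,M_0,M_4)\le H(A_4|M_4,T)+\delta\le kh+\delta.
\end{equation}

Alternating $J$ makes states two steps apart nearly independent. Indeed, let $\Xi=(T,\sa_0,\sbb_1,A_1,Y_2)$. Given $\Xi$, the variable $Q_2$ is a function of $\sa_2$. It also determines $\sa_1$, because $Q_1$ and $Q_2$ reveal the two different components of $K$ in $\sa_1$. Thus, by \eqref{eq:tight},
\begin{align*}
H(\sa_2|\Xi)&=H(Q_2|\Xi)+H(\sa_2|\Xi,Q_2)\\
&\ge H(\sa_1|U_1,\sbb_1,T)-kg+H(\sa_2|U_2,\sbb_2,T)\ge k(g+2h)-o(k).
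\end{align*}
It follows that $I(\sa_0;\sa_2|T,J)=o(k)$. Likewise, $I(\sa_2;\sa_4|T,J)=o(k)$.

Let $B^\circ$ be uniform on $G^k$ and independent of everything else, and put $\Lambda=(T,J,\sa_2,M_0,M_4,B^\circ)$. Given $\Lambda$, the variables $\tilde A=A_4B^\circ$ and $\tilde A'=A_0B^\circ$ are independent. For $s\in\{0,4\}$, \eqref{eq:z} gives
\[
H(z(A_sB^\circ)|\Lambda)\ge H(z(A_sB^\circ)|M_s,T,B^\circ)-I(\sa_s;J,\sa_2|T)\ge kh-\delta.
\]
For each value of $\Lambda$, consider the three nonnegative quantities
\[
kh-H(z(\tilde A)),\qquad kh-H(z(\tilde A')),\qquad H(\tilde A\tilde A'^{-1})-H(z(\tilde A)).
\]
By the preceding bound and \eqref{eq:small}, their sum has mean at most $\delta$. For large $k$, a value of $\Lambda$ at which the sum is at most its mean gives a $(c/N)$-pair.

\section{Proof of Proposition \ref{prop:group} (Converse)}\label{app:group}
For each admissible $p$, take an $\epsilon$-pair $(A,A')$ with $\epsilon=p^{-4}$, and let $k$ be its length. In this appendix, $o(k)$ means at most $k$ times a quantity that depends only on $p$ and the wiring problem and vanishes as $p\to\infty$.

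The Ruzsa distance is $d[Z;Z']=H(Z-Z')-\frac12H(Z)-\frac12H(Z')$, evaluated on independent copies. It satisfies the triangle inequality. Let $U_D$ be uniform on a subspace $D$. Since $H(Z-U_D)=H(Z\bmod D)+\log|D|\ge H(Z)$, both $H(Z\bmod D)$ and $|H(Z)-\log|D||$ are at most $2d[Z;U_D]$. We use three known results.
\begin{itemize}
\item \cite[Theorem 1.3]{GGMT}: For random vectors $Z,Z'$ over $\FF_p$, some subspace $D$ has $d[Z;U_D]$ and $d[Z';U_D]$ both $O(p^3d[Z;Z'])$, with an absolute constant.
\item \cite{Marton}: A random sequence of length $k$ whose entropy is within $t$ of the maximum can be coupled with a uniform one at expected Hamming distance at most $\sqrt{kt}$.
\item \cite{BLR,BCHKS}: If $f:\FF_2^n\to\FF_2$ violates $f(S+S')=f(S)+f(S')$ on a fraction $t$ of all pairs, it differs from some linear function on at most a fraction $t$ of all points.
\end{itemize}

\emph{Step 1: A subspace.}
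Write $A=(A_V,x)$ and $W=A'^{-1}=(W_V,w)$. Then $AW=(P_V,q)$, with $P_V=A_V+xW_V$ and $q=xw$. Put $\eta=2\epsilon k$. The entropy $H(AW)$ exceeds each of $H(A)$ and $H(W)$ by at most $\eta$. Also,
\[
H(AW)\ge\max\{H(x),H(w)\}+H(P_V|x,w).
\]
Thus $H(P_V|x,w)\le\min\{H(A_V|x),H(W_V|w)\}+\eta$.

Let $\alpha_x$ be the law of $x^{-1}A_V$ given $x$, and $\beta_w$ the law of $-W_V$ given $w$. We have shown that $\EE\,d[\alpha_x;\beta_w]\le\eta$. Choose $x_1,w_1$ with
\[
d[\alpha_{x_1};\beta_{w_1}]+\EE\,d[\alpha_{x_1};\beta_w]+\EE\,d[\alpha_x;\beta_{w_1}]\le3\eta .
\]
The first result above and the triangle inequality give a subspace $D\le V^k$ with $\EE\,d[\alpha_x;U_D]$ and $\EE\,d[\beta_w;U_D]$ both $O(p^3\eta)=o(k)$. Consequently,
\begin{equation}\label{eq:D}
H(A_V\bmod xD\,|\,x),\quad H(P_V\bmod xD\,|\,x,q),\quad \big|H(A_V|x)-\log|D|\big|\quad\text{are all }o(k).
\end{equation}

For an $\FF_p$-linear map $\psi$ on $V^k$, define $\partial(\psi)=\dim(D+\psi D)-\dim D$. This is at most the rank of $\psi$, and scalar multiplication does not increase it. Both $\partial(\psi+\psi')$ and $\partial(\psi\psi')$ are at most $\partial(\psi)+\partial(\psi')$.

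\emph{Step 2: Symmetries.}
Draw $\tilde x$ from the law of $x$ given $AW$, conditionally independently of $x$. Since $I(x;AW)\le H(AW)-H(W)\le\eta$,
\[
H(P_V|x,\tilde x,q)\ge H(P_V|q)-2\eta\ge H(A_V|x)-2\eta\ge\log|D|-o(k).
\]
By \eqref{eq:D}, the left side is at most $\EE\log|xD\cap\tilde xD|+o(k)$. Hence $\gamma=x^{-1}\tilde x$ satisfies $\EE\,\partial(\gamma)=o(k)$. Moreover, the lower bound on $H(z(A))$ gives
\[
H(\gamma^*)\ge H(x^*)-I(x;\tilde x)\ge k\log|\Gamma^*|-2\eta.
\]

For $\zeta\in(\Gamma^*)^k$, let $\partial^*(\zeta)=\min\{\partial(\gamma):\gamma^*=\zeta\}$. Changing one letter of $\zeta$ changes this by at most $4m$. The coupling result therefore shows that $\partial^*$ has mean $o(k)$ under the uniform law. It is subadditive, and every $\zeta$ is a product of two uniformly distributed elements. Thus
\begin{equation}\label{eq:sym}
\partial^*(\zeta)=o(k)\quad\text{for every }\zeta.
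\end{equation}

Next, $\log|D|\le H(AW)+o(k)\le kh+o(k)$. By \eqref{eq:D} we also have
\[
k(h-\epsilon)\le H(z(A))\le k\log|\Gamma|+\EE\log\big|(xD+V_0^k)/V_0^k\big|+o(k).
\]
Divide both bounds by $\log p$, and replace $D$ by $xD$ for a suitable value of $x$. This preserves \eqref{eq:sym}, because $\Gamma$ is abelian, and gives
\begin{equation}\label{eq:dim}
\dim D\le2n+o(k),\qquad \dim(D+V_0^k)\ge4n-o(k).
\end{equation}

\emph{Step 3: Separators.}
For a set $\Sigma$ of nodes, let $\Pi_\Sigma$ be the coordinate projection. Call $\Sigma$ a \emph{separator} if $\partial(\Pi_\Sigma)=o(k)$. Since $\Pi_{\Sigma\triangle\Sigma'}=(\Pi_\Sigma-\Pi_{\Sigma'})^2$, a symmetric difference of boundedly many separators is a separator.

Fix a test $\tau$ and a family of its marked cells. By \eqref{eq:sym}, there is $\gamma$ with $\partial(\gamma)=o(k)$ that equals the generator on this family and is trivial on the other marked cells. The primes $r_\tau$ are distinct, so the $\tau$-component $\gamma_\tau$ is a bounded power of $\gamma$. Furthermore,
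\[
1-r_\tau^{-1}\sum_{t=0}^{r_\tau-1}\gamma_\tau^t=\Pi_\Sigma,
\]
where $\Sigma$ is the union of the cells on which $\gamma_\tau$ is nontrivial. We have proved:
\begin{center}
$(*)$ \emph{Every family of marked cells of a test is the marked part of a separator that is a union of cells.}
\end{center}

We claim that $D^-=\Pi_{\mathcal N^-}D$ has dimension $2n-o(k)$. Use the basic test with marked left slots. Choosing all marked cells gives an element $\gamma_\tau$ that acts on left nodes as $\theta=\theta_\tau\notin\FF_p$. Hence $D'=D^-+\theta D^-$ is an $\FF_{p^2}$-subspace of dimension $\dim D^-+o(k)$. Choose $S\subseteq\mathcal N^-$ such that $\Pi_S$ maps $D'$ bijectively onto $\FF_{p^2}^S$, and put $\bar S=\mathcal N^-\setminus S$. By $(*)$, $S$ is the left part of a separator, so
\[
\dim\Pi_SD+\dim\Pi_{\bar S}D=\dim(D^-+\Pi_SD^-)\le\dim D^-+o(k).
\]
As $\dim\Pi_SD=\dim D^-$, we get $\dim\Pi_{\bar S}D=o(k)$. Projecting the second bound in \eqref{eq:dim} onto $\bar S$ gives $2|\bar S|\le|\bar S|+o(k)$. Thus $|S|=n-o(k)$, which proves the claim. The other basic test gives the same conclusion for $\Pi_{\mathcal N^+}D$.

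If a separator $\Sigma$ has $s$ left nodes and $s'$ right nodes, it follows that
\[
2n+o(k)\ge\dim\Pi_\Sigma D+\dim\Pi_{\Sigma^c}D\ge2\max\{s,s'\}+2\max\{n-s,n-s'\}-o(k).
\]
Therefore every separator is \emph{balanced}: $|s-s'|=o(k)$.

\emph{Step 4: The wiring.}
Using $(*)$, choose for each $S\subseteq\mathcal N^-$ a set $\varphi(S)\subseteq\mathcal N^+$ such that $S\cup\varphi(S)$ is a separator. Balance gives, for all $S$ and $S'$,
\[
|\varphi(S)|=|S|+o(k),\qquad |\varphi(S\triangle S')\triangle\varphi(S)\triangle\varphi(S')|=o(k).
\]
Apply the linearity result to each indicator $\mathbf 1\{j\in\varphi(S)\}$. We obtain sets $E_j\subseteq\mathcal N^-$ such that $\Phi(S)=\{j:|E_j\cap S|\text{ is odd}\}$ satisfies $\EE|\varphi(S)\triangle\Phi(S)|=o(k)$ for uniform $S$. Writing a fixed $S$ as $S'\triangle(S\triangle S')$ with $S'$ uniform extends this bound to every $S$. In particular, $|\Phi(S)|=|S|+o(k)$ for every $S$.

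Average the last identity over random sets of density $1/2$, and then of density $1/4$:
\[
\#\{j:E_j\ne\emptyset\}=n-o(k),\qquad \sum_j\tfrac12\big(1-2^{-|E_j|}\big)=\tfrac n4+o(k).
\]
A singleton contributes $1/4$ to the sum and a larger set at least $3/8$. So all but $o(k)$ of the $E_j$ are singletons. Let $S_0$ be the set of left nodes that do not occur as such a singleton. Then $|\Phi(S_0)|=o(k)$, whence $|S_0|=o(k)$. Thus there is a bijection $\mu:\mathcal N^-\to\mathcal N^+$ with $|\varphi(S)\triangle\mu(S)|=o(k)$ for every $S$.

Finally, let $S\cup S'$ be any separator, with left part $S$ and right part $S'$. Then $S'\triangle\varphi(S)$ is a separator without left nodes, so it has size $o(k)$ by balance. Hence $S\cup S'$ splits only $o(k)$ pairs of $\mu$. By $(*)$, the wiring $\mu$ has error $o(k)$.

\section{Proof of Proposition \ref{prop:wire}}\label{app:wire}
We use the following result of \cite{BCLV,BCV}. From a Turing machine one can compute a finite set $\mathcal W$ of words in a finitely generated free group and a family $\mathcal F$ of subsets of $\mathcal W$ with the following property. For an action $\sigma$ of the free group on $[k]$, call $i$ \emph{good} if $\{u\in\mathcal W:\sigma_u(i)=i\}\in\mathcal F$. If the machine halts, some finite action has only good points. Otherwise, the fraction of points that are not good is bounded away from zero over all finite actions.

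This is the reduction from tailored games to subgroup tests in \cite{BCLV}, combined with the main theorem of \cite{BCV}, after merging all challenges of positive probability into one. We may assume $\mathcal F\ne\emptyset$, since otherwise we can take $\mathcal W=\{1\}$ and $\mathcal F=\{\emptyset\}$.

\emph{Routes.}
A \emph{step} is an ordered pair $(\kappa,\kappa')$ of slots on opposite sides. A wiring turns it into a partial injection of $[k]$, which sends $i$ to $j$ if $(i,\kappa)$ is matched with $(j,\kappa')$. A \emph{route} is a sequence of steps $(\kappa_1,\kappa_1'),\ldots,(\kappa_t,\kappa_t')$ on $2t$ distinct slots, and acts by composition. We may require a route to be \emph{closed} (it fixes every point at which it is defined) or \emph{void} (it is defined nowhere).

Each requirement is expressed by a test. The pairs $\{\kappa_j',\kappa_{j+1}\}$ are unmarked classes. The slots $\kappa_1$ and $\kappa_t'$ form one marked class in the closed case and two marked classes in the void case. All other slots are unmarked singletons.

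A point that violates the requirement gives a path of matched pairs between two different marked cells. Different points give paths with no pair in common. For a uniformly random family of marked cells, each such path must contain a split pair with probability at least $1/2$. Hence error $e$ implies at most $2e$ violations.

Conversely, suppose that there are no violations, and that two slots of the route are matched only if they form one of its steps. In the graph whose vertices are cells and whose edges are matched pairs, cells off the route are leaves. A path between different marked cells would thus follow the route and give a violation. So each component contains at most one marked cell, and the test is passed with error zero.

\emph{Construction.}
Let $\mathcal L=\mathcal F\times[2|\mathcal W|+1]$ be the set of labels. The slots are grouped into gadgets. Each occurrence $o$ of a letter in a word of $\mathcal W$ has a gadget with one left slot $o^-$ and one right slot $o^+$. Let $\langle u\rangle$ be the route through the gadgets of the word $u$, in the order in which its letters act, going from right slot to left slot for inverse letters.

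There are also two label gadgets, each with $|\mathcal L|$ left slots and with right slots indexed by $\mathcal L$. One left slot in each is distinguished. Let $e_{t,l}$ be the step from the distinguished slot of label gadget $t$ to its right slot $l$. Besides the basic tests, we impose the following requirements.
\begin{enumerate}
\item Every step between different gadgets is void, and every step within a label gadget is closed.
\item If $o\ne\tilde o$ are occurrences of the same generator or its inverse, the route $(o^-,o^+),(\tilde o^+,\tilde o^-)$ is closed.
\item For $l\ne l'$, the route $e_{1,l},e_{2,l'}$ is void.
\item Let $l=(F,j)\in\mathcal L$ and $u\in\mathcal W$. If $u\in F$, the route $e_{1,l},\langle u\rangle$ is closed. If $u\notin F$, the route $e_{1,l},\langle u\rangle,e_{2,l}$ is void.
\end{enumerate}

Suppose that every point of $\sigma$ is good. The graph joining $i$ to $\sigma_u(i)\ne i$, for $u\in\mathcal W$, has degree at most $2|\mathcal W|$. Color it properly with $2|\mathcal W|+1$ colors, and label each point by the set of words fixing it and its color. Wire each occurrence gadget according to the permutation of its generator. In both label gadgets, match the distinguished node at $i$ with the node of its label at $i$, and match the remaining nodes at $i$ among themselves. No requirement is violated. Matched pairs stay within gadgets, and different steps of a route lie in different gadgets. Hence the wiring has error zero.

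Conversely, take wirings with error $o(k)$, so that each requirement has $o(k)$ violations. By 1) and 2), the occurrence gadgets agree with an action $\sigma$ on $[k]$ outside $o(k)$ points. By 1) and 3), the two label gadgets define a common labeling outside $o(k)$ points. By 4), all but $o(k)$ points $i$ have the following property. If $i$ has label $(F,j)$, then $\sigma_u(i)=i$ for $u\in F$, while for $u\notin F$ the point $\sigma_u(i)$ has a different label and so differs from $i$. These points are good. Therefore the machine halts.

\begin{thebibliography}{99}
\bibitem{WLG} C.-Y. Wang, S. H. Lim, and M. Gastpar, ``Information-theoretic caching: Sequential coding for computing,'' arXiv:1504.00553.
\bibitem{MN} M. A. Maddah-Ali and U. Niesen, ``Fundamental limits of caching,'' \emph{IEEE Trans. Inf. Theory}, vol. 60, 2014.
\bibitem{LWG} S. H. Lim, C.-Y. Wang, and M. Gastpar, ``Information theoretic caching: The multi-user case,'' arXiv:1604.02333.
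\bibitem{Korner} J. K\"orner, ``The concept of single-letterization in information theory,'' in \emph{Open Problems in Communication and Computation}. Springer, 1987.
\bibitem{HLL} M. Huang, Y. Liu, and Y. Liu, ``Sub-optimality of Marton's inner bound for the two-receiver broadcast channel,'' arXiv:2608.19869.
\bibitem{Li} C. T. Li, ``Undecidability of network coding, conditional information inequalities, and conditional independence implication,'' arXiv:2205.11461.
\bibitem{Yashfe} G. Yashfe, ``On the recognition problem for limits of entropy functions,'' arXiv:2509.06302.
\bibitem{EP} D. Elkouss and D. P\'erez-Garc\'ia, ``Memory effects can make the transmission capability of a communication channel uncomputable,'' \emph{Nature Commun.}, vol. 9, 2018.
\bibitem{BCLV} L. Bowen, M. Chapman, A. Lubotzky, and T. Vidick, ``The Aldous--Lyons conjecture I: Subgroup tests,'' arXiv:2408.00110.
\bibitem{BCV} L. Bowen, M. Chapman, and T. Vidick, ``The Aldous--Lyons conjecture II: Undecidability,'' arXiv:2501.00173.
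\bibitem{JNVWY} Z. Ji, A. Natarajan, T. Vidick, J. Wright, and H. Yuen, ``MIP*=RE,'' \emph{Commun. ACM}, vol. 64, 2021.
\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners, and T. Tao, ``Marton's conjecture in abelian groups with bounded torsion,'' arXiv:2404.02244.
\bibitem{KM} J. K\"orner and K. Marton, ``How to encode the modulo-two sum of binary sources,'' \emph{IEEE Trans. Inf. Theory}, vol. 25, 1979.
\bibitem{Tao} T. Tao, ``Sumset and inverse sumset theory for Shannon entropy,'' \emph{Combin. Probab. Comput.}, vol. 19, 2010.
\bibitem{BLR} M. Blum, M. Luby, and R. Rubinfeld, ``Self-testing/correcting with applications to numerical problems,'' \emph{J. Comput. Syst. Sci.}, vol. 47, 1993.
\bibitem{BCHKS} M. Bellare, D. Coppersmith, J. H{\aa}stad, M. Kiwi, and M. Sudan, ``Linearity testing in characteristic two,'' \emph{IEEE Trans. Inf. Theory}, vol. 42, 1996.
\bibitem{Dougherty} R. Dougherty, ``Is network coding undecidable?'' talk at BIRS Workshop 09w5103, 2009.
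\bibitem{Marton} K. Marton, ``A simple proof of the blowing-up lemma,'' \emph{IEEE Trans. Inf. Theory}, vol. 32, 1986.
\end{thebibliography}
\end{document}
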